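\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Tw}{{\rm Tw}}
\newcommand{\pf}{\noindent{\it Proof. }}
\newcommand{\eop}{\ $\Box$\medskip}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1.} {\it #2}\smallskip}

\begin{document}

\title{\bf Mode locking for twist maps of ${\rm T^2}$:\\ prescribed flux and almost every parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Addas-Zanata proved that the vertical rotation interval of a $C^r$-generic area-preserving twist map of the torus is locally constant, with rational endpoints. We prove that this holds inside every level set of the flux, in particular among exact maps, for all $1\le r\le\infty$. We also prove that mode locking is dense in every monotone one-parameter family, wherever the interval is not a point. Finally, we pass from density to full measure for a class of families which contains the standard family $S_K$ for large $K$. On the whole half-line $K\ge 2\pi$, the upper endpoint of the rotation interval of $S_K$ is a complete devil's staircase, and the parameters without mode locking form a set of Hausdorff dimension smaller than one.
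\end{abstract}

\section{Introduction and main results}

A homeomorphism of the torus homotopic to a Dehn twist lifts to the vertical annulus. The average speeds at which orbits move up or down this annulus form its vertical rotation interval. The basic examples are the twist maps
\begin{equation}\label{std}
S_\phi(x,y)=(x+y+\phi(x),\ y+\phi(x)),
\end{equation}
where $\phi$ is $1$-periodic. For $\phi(x)=\frac K{2\pi}\sin 2\pi x$ this is the standard map, denoted $S_K$.

By Theorems 2 and 3 of \cite{AZ25}, the interval is locally constant and has rational endpoints on an open and dense set of $C^r$ twist maps, and also of area-preserving ones. The perturbations used there are vertical translations, followed by a passage to a generic family. Translations change the flux so, as remarked in \cite{Du}, exact maps are not covered. We consider three questions:

\begin{itemize}
\item is mode locking generic when the flux is prescribed?
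\item is it dense in a given family, which we are not allowed to perturb?
\item does it hold for Lebesgue almost every parameter, for instance in the standard family?
\end{itemize}

\noindent{\bf Notations and definitions:}
\medskip

1) Let $\A={\rm T^1}\times\R$. For an integer $k\ne0$, ${\rm Diff}^r_k$ is the set of $C^r$ diffeomorphisms $f$ of $\A$ (homeomorphisms if $r=0$) with a lift to the plane satisfying $\widetilde f(x+n,y+m)=\widetilde f(x,y)+(n+km,m)$ for $n,m\in\Z$. After conjugating by $(x,y)\mapsto(-x,y)$, we always assume $k>0$. We write $f+t$ for $f+(0,t)$, and $p_1,p_2$ for the coordinate projections.

2) The vertical rotation interval is $\rho_V(f)=[\rho^-(f),\rho^+(f)]$, where
$$\rho^+(f)=\lim_{n\to\infty}\frac1n\max_z\,\bigl(p_2(f^n(z))-p_2(z)\bigr),$$
and $\rho^-$ is defined with the minimum. Conjugation by $(x,y)\mapsto(-x,-y)$ turns statements about $\rho^+$ into statements about $\rho^-$.

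3) $\Tw^r_k$ is the set of area-preserving $f\in{\rm Diff}^r_k$ with $\partial_y(p_1\circ\widetilde f)>0$. The {\it flux} of $f$ is $\int_{\rm T^2}(p_2\circ f-p_2)$. It belongs to $\rho_V(f)$, and it equals the algebraic area between an essential circle and its image. Exact maps are those with flux zero.

4) We say that $\rho^+$ is {\it locked} at $f$ if it is rational and constant on a neighborhood of $f$ in ${\rm Diff}^0_k$. The map $f$ is {\it locked} if both $\rho^+$ and $\rho^-$ are locked at $f$. This is an open condition. For $f\in\Tw^r_k$ it implies $\rho^-<\rho^+$, since the flux of $f+t$ varies with $t$.

5) For $f\in\Tw^r_k$, define $g,g'$ by
$$\widetilde f(x,y)=(x',y')\iff y=g(x,x')\ \text{ and }\ y'=g'(x,x').$$
Put $\Delta(x_-,x,x_+)=g(x,x_+)-g'(x_-,x)$ and, for a real sequence $x$, $\Delta_i(x)=\Delta(x_{i-1},x_i,x_{i+1})$. Orbits of $\widetilde f$ correspond to sequences with $\Delta_i(x)=0$ for all $i\in\Z$, which we also call {\it orbits}. A finite or infinite sequence is a {\it supersolution} if $\Delta_i\le0$ at all its interior indices. For the maps (\ref{std}), $\Delta=x_--2x+x_+-\phi(x)$.

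6) An orbit $x$ is {\it lowest} if there are no indices $a<i<b$ and no supersolution $v$ on $[a,b]$ with $v_a>x_a$, $v_i<x_i$ and $v_b>x_b$. {\it Highest} orbits are defined symmetrically.

7) A {\it family} is a path $(f_s)_{s\in J}$ in $\Tw^2_k$, jointly $C^2$ in $(s,z)$, where $J$ is an open interval. We write $\Delta^s$ for the function associated to $f_s$. The family is {\it positive} if $\partial_s\Delta^s_i(x)<0$ for all $s$, all $i$ and all lowest orbits $x$ of $f_s$. For every $f\in\Tw^2_k$ the family $f+s$ is positive, because $\Delta^s=\Delta-s$.

8) A family in $\Tw^2_1$ is {\it convex} if there are a compact interval $I$ of length less than $1$, and an increasing $C^2$ diffeomorphism $\theta$ from an interval onto $I$, such that for all $s$:
\begin{itemize}
\item[(C1)] all terms of all lowest orbits of $f_s$ belong to $I+\Z$;
\item[(C2)] $\partial_s\Delta^s<0$ on $I^3$;
\item[(C3)] $\Delta^s\circ(\theta\times\theta\times\theta)$ has a positive definite Hessian.
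\end{itemize}

Our first result needs no genericity assumption.

\begin{theorem}\label{fam}
Let $(f_s)$ be a positive family. The function $\rho(s)=\rho^+(f_s)$ is continuous and non-decreasing, and $\rho^+$ is locked at $f_s$ whenever $\rho$ is constant near $s$. If $\rho(s)$ is rational and $\rho_V(f_s)$ is not a point, then $\rho$ is constant on a one-sided neighborhood of $s$. Hence $\rho^+$ is locked on an open and dense subset of $\{s:\rho^-(f_s)<\rho^+(f_s)\}$.
\end{theorem}

\begin{corollary}\label{trans}
For every non-constant $\phi\in C^2({\rm T^1})$, the map $S_\phi+t$ is locked for an open and dense set of $t\in\R$.
\end{corollary}

The next theorem answers the first question.

\begin{theorem}\label{flux}
Let $1\le r\le\infty$ and $\omega\in\R$. In the space of maps in $\Tw^r_k$ with flux $\omega$, there is an open and dense set on which $\rho_V$ is locally constant and has rational endpoints. More precisely, in this space:
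\begin{itemize}
\item locked maps are dense among the maps with $\rho_V\ne\{\omega\}$;
\item if $\omega$ is irrational, locked maps are dense.
\end{itemize}
\end{theorem}

Irrational fluxes are dense, so this contains Theorem 3 of \cite{AZ25}. The second item fails for $\omega=0$ and large $r$: by KAM theory, $\rho_V=\{0\}$ on an open set of exact maps.

For convex families, density can be replaced by a much stronger conclusion.

\begin{theorem}\label{meas}
In a convex family, the set of parameters $s$ such that $\rho^+$ is not locked at $f_s$ has Hausdorff dimension at most $0.99$. In particular, it has Lebesgue measure zero.
\end{theorem}

\begin{corollary}\label{stand}
For the standard map, the following holds.
\begin{itemize}
\item On $[2\pi,\infty[$, the function $K\mapsto\rho^+(S_K)=-\rho^-(S_K)$ is continuous and non-decreasing, and it takes each rational value $p/q\ge1$ on a non-degenerate interval. The set of $K\ge2\pi$ for which $S_K$ is not locked has Hausdorff dimension at most $0.99$.
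\item For $K\ge3\pi$, the map $S_K$ has a neighborhood in $\Tw^2_1$ all of whose elements $f$ have the following property: $f+t$ is locked for all $t\in\R$ outside a set of Hausdorff dimension at most $0.99$.
\end{itemize}
\end{corollary}

The range $K\ge2\pi$ is exactly the one where $\rho^+(S_K)\ge1$. We do not know whether full measure holds for smaller $K$, or without convexity, and we do not expect $0.99$ to be optimal. We have not been able to remove the twist condition.

Theorem \ref{meas} is a two-dimensional counterpart of results of \'Swi\c atek \cite{Sw} and Veerman \cite{Ve} on circle maps. Aubry's staircase, studied in \cite{SX}, is a different object: it concerns horizontal rotation numbers of action minimizers. Locking at rational vectors was proved in \cite{AL} for analytic area-preserving maps homotopic to the identity. Our use of supersolutions follows Angenent \cite{An}; related order arguments on the torus appear in \cite{LC,Sl,AZ05}. Other sources are indicated where they are used.

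\section{Basic tools}

Below, $C$ denotes a large constant and $\lambda>0$ a small one. Their values may change from line to line.

\subsection{Supersolutions and lowest orbits}

Let $f\in\Tw^1_k$ and $\Lambda=\Z(1,1)+\Z(0,k)$. Both $g$ and $g'$ differ from $(x'-x)/k$ by $\Lambda$-periodic functions, and area preservation reads $\partial_2g=-\partial_1g'>0$. So $\Delta$ is strictly increasing in $x_-$ and $x_+$, and it differs from $(x_--2x+x_+)/k$ by a bounded function. Orbits, supersolutions and lowest orbits are preserved by shifts of the index and by the {\it translations} $x_i\mapsto x_i+c+kmi$, with $c,m\in\Z$. We write $\dot x_i=x_{i+1}-x_i$.

The operator $(Q_x\xi)_i=-D\Delta_i(x)\,\xi$ is symmetric and tridiagonal. Its off-diagonal entries are $-b_i$, where $b_i=\partial_2g(x_i,x_{i+1})\in[\lambda,C]$. We will use three elementary facts.

\begin{itemize}
\item[(F1)] A minimum of supersolutions is a supersolution. Lowering the term $x_i$ strictly decreases $\Delta_{i-1}$ and $\Delta_{i+1}$.
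\item[(F2)] If two orbits satisfy $x_i=x_i'$ and $x_{i\pm1}\le x'_{i\pm1}$, they coincide.
\item[(F3)] Suppose that $Q_x$ is not positive semi-definite on vectors supported in a finite set $Z$. Then one can slightly lower all terms of $x$ on some interval contained in $Z$, so that $\Delta_i$ strictly decreases on this interval.
\end{itemize}
For (F3), subtract a small multiple of the positive ground state of $Q_x$ on a component of $Z$ where the lowest eigenvalue is negative.

By definition, the difference of two lowest orbits changes sign at most once, as happens for minimizers in Aubry--Mather theory. For bounded deviations without the twist condition, compare item (b) below with \cite{ATG}.

\begin{lemma}\label{low}
\begin{itemize}
\item[(a)] Lowest orbits exist. If $f_n\to f$ in $\Tw^1_k$, a pointwise limit of lowest orbits of $f_n$ is a lowest orbit of $f$.
\item[(b)] For a lowest orbit $x$, a supersolution $v$ and $i<j$,
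$$|\dot x_j-\dot x_i-k\rho^+(f)(j-i)|\le C,\qquad \dot v_j-\dot v_i\le k\rho^+(f)(j-i)+C.$$
\item[(c)] At the points of a lowest orbit, $\partial_y(p_1\circ\widetilde f^n)>0$ for all $n\ge1$.
\end{itemize}
\end{lemma}

\pf (a) The supersolutions on $[-n,n]$ that vanish at $\pm n$ form a closed set. It is non-empty, as it contains very concave parabolas. It is bounded from below, as second differences are bounded from above. By (F1) it has a least element, and this element satisfies $\Delta_i=0$ for $|i|<n$. It admits no $v$ as in 6), since taking the minimum with $v$ on $[a,b]$ would lower it. Translate so that $(x_0,x_1)$ stays bounded and let $n\to\infty$ along a subsequence. The inequalities in 6) are strict, so the limit is lowest.

For the second claim, suppose that $v$ is as in 6) for the limit orbit. Replace $v_i$ by $v_i-\varepsilon R^{-i}$, with $R$ large and then $\varepsilon$ small. This makes $\Delta_i(v)<0$ for $a<i<b$, which gives a contradiction for large $n$.

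(b) Let $w=v-x$. We claim that $\dot w_j-\dot w_i<k+4$. Otherwise, after translating $x$, we have $\dot w_i\le-2$ and $\dot w_j\ge2$. The minimum of $w$ on $[i,j+1]$ is then at least $2$ below both end values. So $x+c$ is not lowest for some $c\in\Z$, which is absurd.

Let $M_n$ be the maximum of $\dot v_n-\dot v_0$ over all orbits $v$. This sequence is subadditive and $M_n/n\to k\rho^+$, so $M_n\ge kn\rho^+$. By the claim, $M_n-k-4\le\dot x_{i+n}-\dot x_i\le M_n$ for all $i$. Summing over consecutive blocks gives $M_n-k-4\le kn\rho^+$. Both estimates follow.

(c) The operator $Q_x$ is positive semi-definite on finitely supported vectors. Otherwise, apply (F3) and slightly raise the two adjacent terms, to obtain $v$ as in 6). Now let $Q_x\xi=0$, $\xi_0=0$ and $\xi_1>0$. Suppose that there is a first $m>0$ with $\xi_m\le0$. The restriction $\bar\xi$ of $\xi$ to $[1,m-1]$ satisfies $\langle\bar\xi,Q_x\bar\xi\rangle=b_{m-1}\xi_{m-1}\xi_m\le0$. Hence $Q_x\bar\xi=0$, whereas $(Q_x\bar\xi)_0=-b_0\xi_1\neq0$.\eop

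\subsection{Comparison with vertical translations}

The next lemma is a quantitative form of Lemma 1 of \cite{AZ25}.

\begin{lemma}\label{sand}
For $f\in\Tw^1_k$ there is $C$ such that every $h\in{\rm Diff}^0_k$ which is $\delta$-close to $f$, with $\delta$ small, satisfies
$$\rho^+(f-C\delta)\le\rho^+(h)\le\rho^+(f+C\delta).$$
\end{lemma}

\pf Write $\widetilde h=\widetilde f+(e_1,e_2)$ with $|e_1|,|e_2|\le\delta$. For points $z_i=(x_i,y_i)$, put
$$A_i=g(x_i,x_{i+1}-e_1(z_i)),\qquad B_i=g'(x_i,x_{i+1}-e_1(z_i))+e_2(z_i).$$
Orbits of $\widetilde h$ are the solutions of $y_i=A_i=B_{i-1}$. Fix $C$ so that $|A_i-B_{i-1}-\Delta_i(x)|\le C\delta$ always holds. Then orbits of $\widetilde h$ give supersolutions for $f+C\delta$, and Lemma \ref{low}(b) yields the upper bound.

Let $v$ be a lowest orbit of $f-C\delta$, so that $\Delta_i(v)=-C\delta$. Let $w_i=v_i-Ri(n-i)$, with $R$ so large that $\Delta_i(w)\ge C\delta$. Fix $x_0=v_0$ and $x_n=v_n$. Let $x_i$ vary in $[w_i,v_i]$ for $0<i<n$, and let $y_0,\dots,y_{n-1}$ vary in a large interval. The function $A_i-B_{i-1}$ is non-positive on the face $x_i=v_i$ and non-negative on the face $x_i=w_i$. The function $y_i-A_i$ has opposite signs on the two faces corresponding to $y_i$. The Poincar\'e--Miranda theorem gives a segment of orbit of $\widetilde h$ in this box. It satisfies $\dot x_{n-1}-\dot x_0\ge\dot v_{n-1}-\dot v_0$, and the lower bound follows as $n\to\infty$.\eop

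In particular, $\rho^+$ is continuous on $\Tw^1_k$. The function $t\mapsto\rho^+(f+t)$ is non-decreasing by Lemma \ref{low}(b). We quote the following result from \cite{AZ05}; it is also recalled in \cite{AZ25}.

\begin{theorem}\label{irr}
If $f$ is a $C^1$ twist map and $\rho^+(f)$ is irrational, then $\rho^+(f+t)\ne\rho^+(f)$ for all $t\ne0$.
\end{theorem}

Together with Lemma \ref{sand}, it shows that {\it $\rho^+$ is locked at $f$ if and only if $t\mapsto\rho^+(f+t)$ is constant near $0$.}

\subsection{Maps whose interval is an irrational point}

The existence of the graphs in the next lemma is due to Addas-Zanata and Lazaro Aguirre; see \cite[Section 1.1]{TL}. We prove it in the form needed here. Let $\mathcal S$ be a generating function: $d\mathcal S=g'dx'-g\,dx$.

\begin{lemma}\label{graphs}
Let $f\in\Tw^2_k$ and $\rho_V(f)=\{\omega\}$, with $\omega$ irrational. Then $\A$ is covered by the graphs $\Gamma_\beta$, $\beta\in\R$, of uniformly Lipschitz functions $\psi_\beta:{\rm T^1}\to\R$, non-decreasing in $\beta$, such that
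$$\textstyle\int\psi_\beta=\beta,\qquad\psi_{\beta+1}=\psi_\beta+1,\qquad f(\Gamma_\beta)=\Gamma_{\beta+\omega}.$$
For each $\beta$ there are primitives $U_n:\R\to\R$ of $\psi_{\beta+n\omega}$ such that
\begin{equation}\label{calib}
U_{n+1}(x')-U_n(x)\le\mathcal S(x,x'),
\end{equation}
with equality at $(x_n,x_{n+1})$ for every orbit starting on $\Gamma_\beta$.
\end{lemma}

\pf Write $z'\preceq z$ if $z'$ is on the same vertical as $z$ and not above it. Let $h(z)$ be the supremum of $p_2(z_n)-n\omega$ over all $n\ge0$ and all chains $z_0\preceq z$, $z_{i+1}\preceq f(z_i)$. These chains give supersolutions, so $h-p_2$ is bounded, by Lemma \ref{low}(b). It is also periodic and lower semi-continuous. The function $h$ is non-decreasing on verticals and $h\circ f\le h+\omega$. The flux is $\omega$, so integration over the torus shows that equality holds almost everywhere.

Therefore, up to null sets, the indicator function of $\{h<\beta\}$ is non-increasing along verticals, along their images and along their preimages. By the twist condition, its distributional derivative along every vector in a fixed cone around $(0,1)$ is non-positive. So this set is, up to a null set, the region below the graph of a Lipschitz function $\psi_\beta$, with a uniform constant. The function $\beta\mapsto\int\psi_\beta$ is monotone and commutes with the translations by $1$ and by $\omega$. Hence it is a translation, and we can re-index to make it the identity. Then $\psi_\beta$ depends continuously on $\beta$, so the graphs cover $\A$.

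The derivative of $\mathcal S(x,x')+U_n(x)-U_{n+1}(x')$ in $x$ is $\psi_{\beta+n\omega}(x)-g(x,x')$. By the twist condition, it changes sign once, from negative to positive, on the Lipschitz curve formed by the pairs $(x_n,x_{n+1})$. Both partial derivatives vanish on this curve, so the function is constant there. Choosing the additive constants in the $U_n$ successively gives (\ref{calib}).\eop

\section{Proofs}

\subsection{Proof of Theorem \ref{fam} and Corollary \ref{trans}}

The main point is the following.

\begin{proposition}\label{plateau}
Let $f\in\Tw^2_k$. If $\rho^+(f-t)<p/q<\rho^+(f+t)$ for all $t>0$, then $\rho_V(f)=\{p/q\}$.
\end{proposition}

\pf For $c\in\Z$, let $(G_cx)_i=x_{i+q}-kpi-c$. On orbits, $G_c$ corresponds to the planar map $\widetilde f^q-(c,p)$. For all $j\in\Z$,
\begin{equation}\label{shift}
(G_c^{j+1}x-G_c^jx)_i=(G_cx-x)_{i+jq}.
\end{equation}

\step{1}{Every supersolution $v$ with $G_cv=v$ is an orbit.}

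The sequence $\Delta_i(v)$ is $q$-periodic. If it is negative on a class modulo $q$, lower $v$ slightly on this class. It stays negative there and becomes negative on the adjacent classes. Repeating this, we get a $G_c$-invariant supersolution for $f-t$, with $t>0$. By Lemma \ref{low}(b), $\rho^+(f-t)\ge p/q$, a contradiction.

\step{2}{If $x$ is lowest, a negative term of $G_cx-x$ is never followed later by a positive one.}

Otherwise, since it changes sign only once, $G_cx-x$ is non-positive near $-\infty$ and non-negative near $+\infty$. By (\ref{shift}), the minimum $v=\min_jG_c^jx$ is attained at each index. It is a $G_c$-invariant supersolution, hence an orbit. By (F2) it equals some $G_c^jx$. So $G_cx=x$, a contradiction.

\step{3}{For each $\varepsilon>0$ there are a lowest orbit $x$ and an integer $0\le c<kq$ such that $0<(G_cx-x)_i\le\varepsilon$ for all $i<0$.}

Let $x$ be a lowest orbit of $f+t$, with $t>0$. By Lemma \ref{low}(b), $(G_0x-x)_i\to\pm\infty$ as $i\to\pm\infty$. Shift the first index where this sequence is at least $\varepsilon$ to $0$, and translate $(x_0,x_1)$ into a fixed bounded set. For some integer $c$ we now have
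$$(G_cx-x)_0\ge\varepsilon\ge(G_cx-x)_i\quad\text{for all }i<0.$$
The inequalities at $0$ and $-1$ bound $c$. Letting $t\to0$, we obtain a lowest orbit of $f$ with the same property. Step 2 and (F2) give $(G_cx-x)_i>0$ for $i<0$. Finally, translations allow us to change $c$ by any multiple of $kq$.

\medskip
Put $x^j=G_c^jx$ and $\xi_j=x^j_0$. For $j\le-2$ and $i=0,1$, (\ref{shift}) gives $0<x_i^{j+1}-x_i^j\le\varepsilon$. Also, $x^j_1-x^j_0$ stays bounded, because $x^j_q-x^j_0$ does.

\step{4}{$\xi_j\to-\infty$ as $j\to-\infty$.}

If not, $x^j$ converges to a $G_c$-invariant lowest orbit. By Lemma \ref{low}(c), near the corresponding fixed point, $\widetilde f^q-(c,p)$ is given by $y=\gamma(x,x')$, $y'=\gamma'(x,x')$. Here $\gamma,\gamma'$ are $C^2$ and $\partial_2\gamma=-\partial_1\gamma'>0$.

The first $q$ steps of the orbit of $(\xi,\gamma(\xi,\xi))$ extend to a $G_c$-invariant sequence. For this sequence, $\Delta_i=\gamma(\xi,\xi)-\gamma'(\xi,\xi)$ if $q$ divides $i$, and $\Delta_i=0$ otherwise. So $\gamma(\xi,\xi)\ge\gamma'(\xi,\xi)$, by Step 1. As $\gamma(\xi_j,\xi_{j+1})=\gamma'(\xi_{j-1},\xi_j)$, we get, for $j$ near $-\infty$,
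$$\gamma(\xi_j,\xi_{j+1})-\gamma(\xi_j,\xi_j)\le\gamma'(\xi_{j-1},\xi_j)-\gamma'(\xi_j,\xi_j).$$
With $d_j=\xi_{j+1}-\xi_j>0$, Taylor's formula gives $d_j(1-Cd_j)\le d_{j-1}(1+Cd_{j-1})$. The $d_j$ are summable near $-\infty$. Multiplying these inequalities, we find $d_j\le Cd_{j'}$ for all $j'<j$. Since $d_{j'}\to0$, this is absurd.

\medskip
Now let $\varepsilon\to0$ along a sequence for which $c$ is constant. By Step 4, the numbers $\xi_j$, $j\le-2$, are $\varepsilon$-dense modulo $1$. In the limit, for each $\xi\in\R$ we get a $G_c$-invariant lowest orbit with $x_0=\xi$. The difference of two $G_c$-invariant lowest orbits is periodic, so it does not change sign. By (F2), the orbit with $x_0=\xi$ is unique, and by compactness it depends continuously on $\xi$. Thus $f^q-(0,p)$ has an essential circle of fixed points, and $\rho_V(f)=\{p/q\}$.\eop

Let $(f_s)$ be a positive family and fix $s$. By Lemma \ref{low}(a) and compactness, $\partial_s\Delta^{s''}_i(x)\le-\lambda$ for all lowest orbits $x$ of $f_{s'}+t$, provided $s',s''$ are close to $s$ and $|t|$ is small. So for small $\delta>0$, lowest orbits of $f_{s-\delta}$ are supersolutions for $f_s-\lambda\delta$, and lowest orbits of $f_s+\lambda\delta$ are supersolutions for $f_{s+\delta}$. Lemmas \ref{low}(b) and \ref{sand} give
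\begin{align*}
\rho^+(f_s-C\delta)&\le\rho(s-\delta)\le\rho^+(f_s-\lambda\delta),\\
\rho^+(f_s+\lambda\delta)&\le\rho(s+\delta)\le\rho^+(f_s+C\delta).
\end{align*}
Hence $\rho$ is non-decreasing. Moreover, it is constant on one side of $s$ exactly when $t\mapsto\rho^+(f_s+t)$ is constant on that side of $0$. The locking criterion and Proposition \ref{plateau} now give the first two sentences of Theorem \ref{fam}. The last one follows because, on any interval, $\rho$ is either constant or takes a rational value.\eop

For Corollary \ref{trans}, it is enough to show that $\rho_V(S_\phi+t)$ is not a point when the flux is irrational. We use Hopf's argument, as in \cite{BM}. If the interval is a point, (\ref{calib}) shows that every orbit minimizes the action. So $\sum(\xi_{i+1}-\xi_i)^2+\sum\phi'(x_i)\xi_i^2\ge0$ for finitely supported $\xi$. Take $\xi_i=1-\varepsilon\phi'(x_i)$ on $[1,n]$, integrate over the torus, divide by $n$ and let $n\to\infty$. We get $-2\varepsilon\int\phi'^2+O(\varepsilon^2)\ge0$, so $\phi$ is constant.\eop

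\subsection{Proof of Theorem \ref{flux}}

Computing the flux on the circles $x'-x={\rm const}$, we see that it is the mean of $g'-g$ on $\R^2/\Lambda$. Hence mollifying $g$ and $g'$ preserves the flux, as well as the identity $\partial_2g=-\partial_1g'$. The condition $\rho^-<\rho^+$ is open, so it is enough to approximate $C^\infty$ maps $f$.

For a smooth function $H$ on $\R^2/\Lambda$ and small $|s|$, let $f_s$ be the map generated by $\mathcal S+sH$:
$$g_s=g-s\,\partial_1H,\qquad g'_s=g'+s\,\partial_2H.$$
These maps belong to $\Tw^\infty_k$ and have the same flux $\omega$ as $f$.

\step{1}{If $\rho^-(f)<\rho^+(f)$, there is $H$ such that $\partial_1H(x_0,x_1)+\partial_2H(x_{-1},x_0)>0$ for all lowest and all highest orbits $x$ of $f$.}

Let $\mathcal M^+,\mathcal M^-\subset\R^2/\Lambda$ be the sets of pairs $(x_0,x_1)$ of lowest and of highest orbits. By Lemma \ref{low}, they are compact, invariant and disjoint. Suppose that $H$ does not exist. The Hahn--Banach theorem gives a probability measure $m_1$ on $\mathcal M^+\cup\mathcal M^-$ such that
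$$\int\partial_1H\,dm_1+\int\partial_2H\,dm_2=0\quad\text{for all }H,$$
where $m_2$ is the image of $m_1$ under $(x_0,x_1)\mapsto(x_{-1},x_0)$.

Mollify $(m_1,m_2)$ at scale $\eta$ and normalize. We obtain a smooth divergence-free field $(X_1,X_2)$ with mean $(1,1)$, supported in the $\eta$-neighborhood of $\mathcal M^+\cup\mathcal M^-$. Let $\Psi$ be a function on $\R^2$ with gradient $(-X_2,X_1)$. Then $\Psi-(x'-x)$ is $\Lambda$-periodic. Its oscillation is bounded independently of $\eta$, because $\Psi$ is monotone in each variable. So $\Psi$ is defined on $\R^2/\Z(1,1)\simeq\A$, and a regular level contains an essential circle $\Gamma$ of uniformly bounded height.

The field does not vanish on $\Gamma$. So, for small $\eta$, the projection of $\Gamma$ lies in the $\eta$-neighborhood of just one of the two sets, say $\mathcal M^+$. Given $n$, take $\eta$ small enough. By Lemma \ref{low}(b), $f^n$ moves all points of $\Gamma$ vertically by $n\rho^++O(1)$, with an error independent of $n$. Every point of $\A$ lies between two nearby integer vertical translates of $\Gamma$, so the same estimate holds on $\A$. For large $n$, this contradicts $\rho^-<\rho^+$.

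\medskip
With this $H$ and small $|s|$, Lemma \ref{low}(a) shows that $\partial_s\Delta^s_i<0$ on lowest and highest orbits of $f_s$. Theorem \ref{fam} and its version for $\rho^-$ show that $f_s$ is locked for a dense set of small $s$. This proves the first item. The second follows from it and from the next step. Near the skew shift, a perturbation with the same effect is given in \cite{TL}.

\step{2}{If $\rho_V(f)=\{\omega\}$ with $\omega$ irrational and $H=\cos2\pi(x+x')$, then $\rho_V(f_s)$ is not a point for small $s\ne0$.}

Otherwise Lemma \ref{graphs} applies to both $f$ and $f_s$. Fix $\beta$, and let $V_n=U_n^s-U_n$ be the difference of the two primitives. The two graphs have the same mean, so $V_n$ is periodic, with oscillation bounded independently of $n$ and $\beta$. By (\ref{calib}), $V_{n+1}(x_{n+1})-V_n(x_n)\le sH(x_n,x_{n+1})$ along orbits $x$ of $f$ starting on $\Gamma_\beta$. The reverse inequality holds along orbits $x^s$ of $f_s$ starting on $\Gamma^s_\beta$. Hence
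$$s\sum_{i=0}^{n-1}H(x^s_i,x^s_{i+1})\le s\sum_{i=0}^{n-1}H(x_i,x_{i+1})+C.$$
For each of the two maps, the region between the graphs with indices $0$ and $1$ is a fundamental domain of the torus. On it, $\beta$ is uniformly distributed with respect to area. Integrate, divide by $n$ and let $n\to\infty$. In the coordinates $(x,x')$, the invariant area has density $\partial_2g_s$, so
$$0\ge s\int H\,(\partial_2g_s-\partial_2g)=-s^2\int H\,\partial_1\partial_2H=4\pi^2s^2\int H^2.$$
This is a contradiction.

\medskip
The open and dense set in the theorem is the set of locked maps, together with the interior of $\{\rho_V=\{\omega\}\}$ when $\omega$ is rational.\eop

\subsection{Proof of Theorem \ref{meas}}

\noindent{\it Sketch of the proof.} Lowest orbits are coded by sequences of integers, and each finite word becomes possible at a threshold parameter. There are at most $C\ell^6$ words of length $\ell$. Convexity allows us to glue two words along a common part of length $\ell$, at a cost of about $\ell^{-4}$ in the parameter. Suppose that $\rho^+$ is irrational at a typical parameter. Gluing then shows that long pieces of a lowest orbit contain only about $\ell^2$ words of length $\ell$. It also shows that these words cannot recur much sooner than after $\ell^2$ steps. These two properties, used at two scales, are incompatible with the fact that lowest orbits cross at most once.

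\medskip
We may replace $J$ by a compact subinterval. The family is positive, so $\rho(s)=\rho^+(f_s)$ is non-decreasing. By Theorem \ref{fam}, only countably many parameters with rational $\rho(s)$ fail to be locked, and each irrational value is taken at most once. It remains to bound the dimension of $\{s:\rho(s)\notin\mathbb Q\}$.

\subsubsection{Words and thresholds}

By (C1), a lowest orbit can be written uniquely as $x_i=n_i+u_i$, with $n_i\in\Z$ and $u_i\in I$. Its {\it itinerary} is $a_i=n_{i-1}-2n_i+n_{i+1}$. Since $k=1$,
$$\Delta^s_i(n+u)=a_i+\Delta^s_i(u).$$
So itineraries take values in a fixed finite set. A {\it word} is a finite block of the itinerary of a lowest orbit of some $f_s$, $s\in J$.

An {\it $s$-support} of a word $W=a_1\dots a_\ell$ is a vector $(u_0,\dots,u_{\ell+1})\in I^{\ell+2}$ with $a_i+\Delta^s_i(u)\le0$ for $1\le i\le\ell$. The {\it threshold} $\tau(W)$ is the least $s\in J$ for which there is one. By (C2) and (F1), for each $s\ge\tau(W)$ there is a least $s$-support. Blocks of the itinerary of a lowest orbit of $f_s$ satisfy $\tau\le s$.

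\begin{lemma}\label{count}
There are at most $C\ell^6$ words of length $\ell$.
\end{lemma}

\pf We use the induction behind the Sauer--Shelah lemma \cite{Sa}, modulo translations. Say that two vectors {\it alternate $j$ times} if their difference has strictly alternating signs at some $j$ increasing indices. Let $X_m$ be the set of vectors $(n_0,\dots,n_m)$ coming from lowest orbits, for all $s\in J$. It is invariant under the group $\mathcal A$ of integer affine sequences. We must bound $\#(X_{\ell+1}/\mathcal A)$.

If $s\le s'$, a lowest orbit of $f_s$ is a supersolution for $f_{s'}$. Also, $n_i>n'_i$ implies $x_i>x'_i$. So two elements of $X_m$ never alternate $4$ times.

In a set of vectors, call an element {\it non-maximal} if another element is obtained from it by increasing the last entry. The remaining elements of $X_m$ correspond bijectively to $X_{m-1}$. Let $Y$ be the set of $n=(n_0,\dots,n_{m-1})$ such that $(n,0)$ is a non-maximal element of $X_m$. Let $\mathcal A'$ be the group generated by the sequence $i\mapsto i-m$. Then
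$$\#(X_m/\mathcal A)\le\#(X_{m-1}/\mathcal A)+\#(Y/\mathcal A').$$
Two elements of $Y$ never alternate $3$ times, because they can be extended to $X_m$ with either sign of the difference at the index $m$.

Let $Y_j$ be the set of truncations of elements of $Y$ to $[0,j]$. Clearly $\#(Y_0/\mathcal A')\le m$. Modulo $\mathcal A'$, the last entry $c$ of an element of $Y_j$ can be taken in $[0,m-j[$. For fixed $c$, two non-maximal elements of $Y_j$ never alternate twice, by the same argument as above. So they form a chain. They extend to vectors with $n_j=c$, $n_m=0$ and bounded second differences, so their entries are at most $Cm^2$ in modulus. Thus the chain has at most $Cm^3$ elements, and
$$\#(Y_j/\mathcal A')\le\#(Y_{j-1}/\mathcal A')+Cm^4.$$
Summing over $j$ and then over $m$ finishes the proof.\eop

\subsubsection{Gluing}

Fix $\kappa=3.99$.

\begin{lemma}\label{decay}
Let $W$ be a word of large length $\ell$ with $\tau(W)\le s-\ell^{-\kappa}$. Let $u,u'$ be the least $s$-supports of two words containing $W$, indexed so that $W$ occupies $[1,\ell]$. Then $|u_i-u'_i|\le\ell^{-200}$ for $|i-\ell/2|\le2$.
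\end{lemma}

\pf Let $\delta=\ell^{-\kappa}$ and $Z=\{i\in[1,\ell]:u_i>\min I\}$. Let $Q=Q_u$ be the operator for $f_s$. Since $u$ is least, (F1) gives $a_i+\Delta_i^s(u)=0$ on $Z$, and (F3) gives $Q\ge0$ on vectors supported in $Z$.

We first record an estimate of Agmon type \cite{Ag}. For any $w$ and any $\chi$ supported in $[1,\ell]$,
\begin{equation}\label{ims}
\langle\chi w,Q(\chi w)\rangle=\sum\chi_i^2w_i(Qw)_i+\sum b_iw_iw_{i+1}(\chi_{i+1}-\chi_i)^2.
\end{equation}
Let $[l,m]\subset[1,\ell]$ and $\gamma=\gamma_1+\gamma_2\in\,]0,1]$. Assume that $Q\ge\gamma_1$ on vectors supported in $Z\cap[l,m]$, and that $0\le w\le C$. Assume also that each $i\in[l,m]$ with $w_i>0$ belongs to $Z$ and satisfies $(Qw)_i\le-\gamma_2w_i$. Take $\chi_i=\exp(\lambda\sqrt\gamma\min(i-l,m-i))$ on $[l,m]$, and $\chi_i=0$ elsewhere. For small $\lambda$, (\ref{ims}) gives $\gamma\sum\chi_i^2w_i^2\le\frac\gamma2\sum\chi_i^2w_i^2+C$. Therefore
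\begin{equation}\label{agmon}
w_i\le C\gamma^{-1/2}\exp\bigl(-\lambda\sqrt\gamma\min(i-l,m-i)\bigr)\quad\text{on }[l,m].
\end{equation}
We will take $\gamma=\lambda\sqrt\delta$. Then $\ell\sqrt\gamma$ grows like a positive power of $\ell$, because $\kappa<4$.

For a vector $v$ with entries in $I$, put
$$z(v)_i=\theta'(\theta^{-1}(u_i))\,\bigl(\theta^{-1}(v_i)-\theta^{-1}(u_i)\bigr).$$
This number has the sign of $v_i-u_i$ and a comparable size. It is non-negative for $i\in[1,\ell]\setminus Z$. By (C3),
\begin{equation}\label{conv}
\Delta^s_i(v)-\Delta^s_i(u)\ge-(Qz(v))_i+\lambda z(v)_i^2.
\end{equation}

Let $v$ be an $(s-\delta)$-support of $W$ and $z=z(v)$. By (C2) and (\ref{conv}),
$$(Qz)_i\ge\lambda(\delta+z_i^2)\quad\text{on }Z.$$
Let $w=\max(-z,0)$. Where $w_i>0$, we have $(Qw)_i\le-(Qz)_i\le-\lambda\sqrt\delta\,w_i$. Apply (\ref{agmon}) on $[1,\ell]$ with $\gamma_1=0$. It gives $w\le\ell^{-10}$ on $[\ell/5,4\ell/5]$.

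So $\zeta=z+2\ell^{-10}$ is positive on this interval. On $Z'=Z\cap[\ell/4,3\ell/4]$ it satisfies
$$(Q\zeta)_i\ge\lambda(\delta+z_i^2)-C\ell^{-10}\ge\lambda\sqrt\delta\,\zeta_i.$$
Identity (\ref{ims}), with $\zeta$ in place of $w$, now shows that $Q\ge\lambda\sqrt\delta$ on vectors supported in $Z'$.

Finally, (\ref{conv}) gives $Qz(u')\ge0$ on $Z$. So (\ref{agmon}) applies to $\max(-z(u'),0)$ on $[\ell/4,3\ell/4]$, with $\gamma_1=\lambda\sqrt\delta$ and $\gamma_2=0$. It gives $u_i\le u'_i+\ell^{-200}$ for $|i-\ell/2|\le2$. Exchanging $u$ and $u'$ completes the proof.\eop

\begin{lemma}\label{glue}
Let $a$ be a bi-infinite integer sequence with $\frac1n(a_1+\dots+a_n)\to\alpha$. Let $W_j$, $j\in\Z$, be disjoint blocks of $a$ of the same large length $\ell$, in increasing order. Let $B_j$ be the block from the beginning of $W_j$ to the end of $W_{j+1}$. Suppose that all $B_j$ are words, with
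$$\tau(B_j)\le s\quad\text{and}\quad\tau(W_j)\le s-\ell^{-\kappa}.$$
Then $\rho(s+\ell^{-100})\ge\alpha$, provided $s+\ell^{-100}\in J$.
\end{lemma}

\pf Between the midpoints of $W_j$ and $W_{j+1}$, let $u$ be the least $s$-support of $B_j$. By Lemma \ref{decay}, $a_i+\Delta^s_i(u)\le C\ell^{-200}$ for all $i$. Let $n$ be an integer sequence with second differences $a$. By (C2), $n+u$ is a supersolution at the parameter $s+\ell^{-100}$. Now apply Lemma \ref{low}(b).\eop

\subsubsection{The exceptional parameters}

Let $E$ be the set of $s\in J$ which satisfy at least one of the following conditions:
\begin{itemize}
\item[(E1)] $\rho(s+\delta)-\rho(s)>\delta^{0.99}$ for arbitrarily small $\delta>0$;
\item[(E2)] $|s-\tau(W)|<|W|^{-8}$ for infinitely many words $W$, where $|W|$ is the length;
\item[(E3)] for infinitely many powers of two $L$, more than $L^{2.05}$ words of length $L$ satisfy $|s-\tau(W)|\le2L^{-\kappa}$.
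\end{itemize}

This set has Hausdorff dimension at most $0.99$. For (E1), disjoint intervals $[s,s+\delta]$ as in the condition have $\sum\delta^{0.99}$ bounded by the total variation of $\rho$, and Vitali's covering lemma applies. For (E2), use Lemma \ref{count} and $\sum_\ell\ell^{6-8\times0.99}<\infty$. For (E3), Lemma \ref{count} shows that the parameters concerned at scale $L$ are covered by $CL^{3.95}$ intervals of length $CL^{-\kappa}$, and $0.99\kappa=3.9501>3.95$.

So the theorem follows from the next statement.

\begin{proposition}
If $s$ is an interior point of $J$ and $s\notin E$, then $\rho(s)$ is rational.
\end{proposition}

\pf Suppose that $\alpha=\rho(s)$ is irrational. Fix a lowest orbit $n+u$ of $f_s$, with itinerary $a$. By Lemma \ref{low}(b), the sums of $a_i-\alpha$ over intervals are uniformly bounded. Write $W_i^\ell=a_{i-\ell}\dots a_{i-1}$.

Let $N$ be the denominator of a convergent of $\alpha$, taken large. Then
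\begin{equation}\label{dioph}
|p-q\alpha|>\frac1{2N}\quad\text{for all integers $p$ and }0<q<N.
\end{equation}
Let $L$ be the power of two with $L^{2.2}\le N<(2L)^{2.2}$. Put $M=\lceil L^{1.12}\rceil$ and $T=L^{12}$.

\step{1}{After a shift of the index, there are at most $L^{2.05}$ distinct words $W_i^L$ with $0\le i<T$.}

Since (E3) fails, it is enough to find $T$ consecutive indices with $\tau(W_i^L)\ge s-2L^{-\kappa}$. Suppose that there are none. In each interval $[2jT,(2j+1)T[$, pick $i_j$ such that $W_j=W^L_{i_j}$ has $\tau(W_j)<s-2L^{-\kappa}$.

The blocks $B_j$ of Lemma \ref{glue} have lengths between $T$ and $4T$, and $\tau(B_j)\le s$. Since (E2) fails, $\tau(B_j)\le s'=s-(4T)^{-8}$. Also $\tau(W_j)\le s'-L^{-\kappa}$. So $\rho(s'+L^{-100})\ge\alpha$, although $s'+L^{-100}<s$. This is impossible, because $\rho$ is non-decreasing and takes the value $\alpha$ only once.

\step{2}{For $\ell\in\{L/2,M\}$, put $\varepsilon_\ell=\ell^{-3.95}$. There are numbers $D_i^\ell\ge0$ with $\sum_{i=0}^{T-1}D^\ell_i\le2T\varepsilon_\ell$ such that, whenever $W_i^\ell=W_{i+q}^\ell$ and $p=a_i+\dots+a_{i+q-1}$,}
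\begin{equation}\label{return}
p-q\alpha=q\varepsilon_\ell-(D^\ell_i+\dots+D^\ell_{i+q-1}).
\end{equation}

Consider the graph whose vertices are the distinct words $W_i^\ell$, $i\in\Z$, with edges $W_i^\ell\to W^\ell_{i+1}$ labelled $a_i$. A cycle defines a periodic sequence whose blocks of length $\ell$ all occur in $a$. Cut it into consecutive blocks of length $m=\lfloor\ell/2\rfloor$, and apply Lemma \ref{glue} at the parameter $s+m^{-\kappa}$. Since (E1) fails, the mean label of the cycle is at most
$$\rho(s+2m^{-\kappa})\le\alpha+(2m^{-\kappa})^{0.99}\le\alpha+\varepsilon_\ell.$$

Give each edge the weight $a_i-\alpha-\varepsilon_\ell$. Then no cycle has positive weight. Let $h(W)$ be the largest weight of a path ending at $W$, the empty path included. By Lemma \ref{count}, $0\le h\le C\ell^6$. Put
$$D_i^\ell=h(W^\ell_{i+1})-h(W^\ell_i)-(a_i-\alpha-\varepsilon_\ell)\ge0.$$
Identity (\ref{return}) is immediate. The sum over $[0,T[$ is at most $C\ell^6+T\varepsilon_\ell\le2T\varepsilon_\ell$, because $1.12\times9.95<12$.

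\medskip
Put $\beta=16N\varepsilon_{L/2}$, so that $N\beta$ is comparable to $L^{0.45}$. Call a pair $(i,q)$, with $0\le i<T$ and $0<q<N$, a {\it crossing} if $p=a_i+\dots+a_{i+q-1}$ satisfies $|p-q\alpha|\le\beta$ and, for some $L/2\le\ell<M$,
$$W^\ell_i=W^\ell_{i+q}\quad\text{and}\quad(a_{i+q}-a_i)(a_{i+q-\ell-1}-a_{i-\ell-1})<0.$$
A crossing determines $\ell$, which is the length of the longest common past of $i$ and $i+q$.

\step{3}{There are at most $CTN\beta^2$ crossings.}

By (\ref{dioph}), there are at most $4N\beta+1$ possible pairs $(p,q)$. Fix one, and let $e_j=n_{j+q}-n_j-pj$. For each integer $c$, the sequence $e-c$ is the difference of the integer sequences of two lowest orbits of $f_s$. So it changes sign at most once.

At a crossing $(i,q)$, the sequence $e$ equals some integer $c$ on $[i-\ell-1,i]$, and $e-c$ has opposite signs at $i-\ell-2$ and $i+1$. Hence different crossings give different values of $c$, and all these values lie between $e_{-M-2}$ and $e_T$. Since $\dot n_j-j\alpha$ is bounded,
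$$|e_T-e_{-M-2}|+1\le(T+M+2)\beta+CN\le3T\beta.$$
This proves Step 3.

\step{4}{There is a set $\Omega\subset[0,T[$ of $N$ consecutive indices such that:
\begin{itemize}
\item[(i)] the words $W_i^M$, $i\in\Omega$, are distinct;
\item[(ii)] if $i<i+q$ belong to $\Omega$ and $W_i^{L/2}=W_{i+q}^{L/2}$, then $|a_i+\dots+a_{i+q-1}-q\alpha|\le\beta$;
\item[(iii)] at most $CL^{0.9}$ crossings $(i,q)$ have $i\in\Omega$.
\end{itemize}}

The interval $[0,T[$ contains at least $T/(2N)$ disjoint windows of length $N$. On each, consider the sum of the $D_i^{L/2}$, the sum of the $D_i^M$ and the number of crossings. Choose a window $\Omega$ where each of these is at most four times its average. The number of crossings is then at most $CN^2\beta^2$, which gives (iii). By (\ref{return}), a repetition of length $\ell\in\{L/2,M\}$ inside $\Omega$ has $|p-q\alpha|\le16N\varepsilon_\ell$. For $\ell=L/2$ this is (ii). For $\ell=M$ it contradicts (\ref{dioph}), because $N^2\varepsilon_M\le CL^{4.4-4.424}$. This gives (i).

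\step{5}{Conclusion.}

We count extensions of words, as in Cassaigne's formula for bispecial factors \cite{Ca}. Put
$$P(\ell)=\#\{W_i^\ell:i\in\Omega\},\qquad R(\ell)=\#\{W_i^\ell a_i:i\in\Omega\}-P(\ell).$$
Then $|P(\ell+1)-P(\ell)-R(\ell)|\le1$.

For a word $W$ counted by $P(\ell)$, consider the set of pairs $(a_{i-\ell-1},a_i)$ with $i\in\Omega$ and $W_i^\ell=W$. Let $\nu_W$ be its cardinality, and let $\nu^-_W,\nu^+_W$ be the cardinalities of its two projections. Directly from the definitions,
$$R(\ell+1)-R(\ell)=\sum_W\,(\nu_W-\nu_W^--\nu_W^++1).$$
The terms of this sum are bounded. A term is non-positive if the set of pairs is a chain for the product order. If it is not a chain and $L/2\le\ell<M$, two incomparable pairs give a crossing, by (ii). This crossing determines $\ell$ and $W$. So by (iii), the total increase of $R$ on $[L/2,M]$ is at most $CL^{0.9}$.

By Step 1, $P(L)\le L^{2.05}$. Hence $R(\ell_0)\le2L^{1.05}+1$ for some $\ell_0\in[L/2,L[$. It follows that $R(\ell)\le CL^{1.05}$ for all $L\le\ell<M$. Using (i), we get
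$$L^{2.2}\le N=P(M)\le L^{2.05}+CML^{1.05}\le CL^{2.17}.$$
This is false for large $N$. The proposition and Theorem \ref{meas} are proved.\eop

\subsection{Proof of Corollary \ref{stand}}

For $S_K+t$ we have $\Delta=x_-+x_+-F(x)-t$, where $F(x)=2x+\frac K{2\pi}\sin2\pi x$. The map $S_K$ commutes with $(x,y)\mapsto(-x,-y)$, so it is enough to deal with $\rho^+$.

\step{1}{For $K\ge3\pi$ and all $t$, the terms of lowest orbits lie in $]0,1/2[\,+\,\Z$.}

If $x$ is lowest, then $F(v)\le F(x_i)$ for all $v<x_i$. Otherwise, replace $x_i$ by $v$ and slightly raise $x_{i\pm1}$, to get a supersolution as in 6). Now $F\le2$ on $[1/2,1]$, while $F(1/4)\ge2$ and $F'(1/4)>0$. So no term lies in $[1/2,1]+\Z$.

\medskip
Fix $K_0\ge3\pi$. By Lemma \ref{low}(a), there is a compact interval $I\subset\,]0,1/2[$ such that (C1) holds for $f+t$, for all $f$ near $S_{K_0}$ and all $t\in[0,1]$. It then holds for all $t$, since adding $1$ to $t$ adds the integer sequence $i(i-1)/2$ to orbits and supersolutions.

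On $I$ we have $F''<0$ and $\partial_KF>0$. For $\theta(v)=v+\varepsilon v^2$, the Hessian in (C3) is diagonal, with entries
$$2\varepsilon,\qquad-(F''\circ\theta)\,\theta'^2-2\varepsilon\,F'\circ\theta,\qquad2\varepsilon.$$
It is positive definite for small $\varepsilon>0$, and this persists for maps $C^2$-close to $S_{K_0}$. So the family $(S_K)$ is convex near $K_0$, and $(f+t)_{t\in\R}$ is convex for all $f$ near $S_{K_0}$.

If $K\ge2\pi m$ for an integer $m\geq1$, the torus map has a fixed point of vertical rotation number $m$, so $\rho^+(S_K)\ge m$. Theorems \ref{fam} and \ref{meas} now give the second item, and also the first one once the range $2\pi\le K\le3\pi$ is understood.

\step{2}{For $2\pi<K<3\pi$ and small $|t|$, $\rho^+(S_K+t)=1$.}

The equation $\frac K{2\pi}\sin2\pi x+t=1$ has a solution, so $\rho^+\ge1$. For the other inequality, note that $\cos2\pi v\le1-16v^2$ for $|v|\le1/4$. This gives $F(1/4+v)\le2+2v-24v^2$ for such $v$, and so $F\le2+1/24$ on $[0,1]$.

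Write any orbit as $n+u$, with $n_i\in\Z$ and $u_i\in[0,1[$. The second differences of $n$ are the integers
$$a_i=F(u_i)+t-u_{i-1}-u_{i+1}.$$
If $|t|\le0.01$, then $a_i\le2$. If $a_i=2$, then $u_{i+1}\le0.06$, so $a_{i+1}\le0.06\,(2+3\pi)+0.01<1$, that is, $a_{i+1}\le0$. Hence the upper mean of $a$ is at most $1$, and $\rho^+\le1$.

\medskip
So $S_K$ is locked, with $\rho_V(S_K)=[-1,1]$, for $2\pi<K<3\pi$. By continuity, the interval is the same for $K=2\pi$ and $K=3\pi$. This finishes the proof.\eop

\begin{thebibliography}{99}

\bibitem{AZ05} S. Addas-Zanata, On properties of the vertical rotation interval for twist mappings, {\it Ergodic Theory Dynam. Systems} 25 (2005).

\bibitem{AZ25} S. Addas-Zanata, On $C^r$-generic twist maps of ${\rm T^2}$, arXiv:2507.22190.

\bibitem{AL} S. Addas-Zanata and P. Le Calvez, Rational mode locking for homeomorphisms of the 2-torus, arXiv:1508.02597.

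\bibitem{ATG} S. Addas-Zanata, F. Tal and B. Garcia, Dynamics of homeomorphisms of the torus homotopic to Dehn twists, {\it Ergodic Theory Dynam. Systems} 34 (2014).

\bibitem{Ag} S. Agmon, {\it Lectures on exponential decay of solutions of second-order elliptic equations}, Princeton University Press, 1982.

\bibitem{An} S. Angenent, Monotone recurrence relations, their Birkhoff orbits and topological entropy, {\it Ergodic Theory Dynam. Systems} 10 (1990).

\bibitem{BM} M. Bialy and R. MacKay, Symplectic twist maps without conjugate points, {\it Israel J. Math.} 141 (2004).

\bibitem{Ca} J. Cassaigne, Complexit\'e et facteurs sp\'eciaux, {\it Bull. Belg. Math. Soc.} 4 (1997).

\bibitem{Du} J. Du, Generic linear momentum escape for twist maps, arXiv:2611.00254.

\bibitem{LC} P. Le Calvez, Construction d'orbites p\'eriodiques par perturbation d'un diff\'eomorphisme de l'anneau d\'eviant la verticale, {\it C. R. Acad. Sci. Paris} 321 (1995).

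\bibitem{Sa} N. Sauer, On the density of families of sets, {\it J. Combin. Theory Ser. A} 13 (1972).

\bibitem{SX} T. Shi and J. Xue, On Aubry's completeness conjecture, arXiv:2605.00305.

\bibitem{Sl} S. Slijep\v cevi\'c, Monotone gradient dynamics and Mather's shadowing, {\it Nonlinearity} 12 (1999).

\bibitem{Sw} G. \'Swi\c atek, Endpoints of rotation intervals for maps of the circle, {\it Ergodic Theory Dynam. Systems} 9 (1989).

\bibitem{TL} D. Tang and Z. Li, Periodic points and local rigidity of skew shifts on the two-torus, arXiv:2612.42093.

\bibitem{Ve} J. J. P. Veerman, Irrational rotation numbers, {\it Nonlinearity} 2 (1989).

\end{thebibliography}

\end{document}
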